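\documentclass[10pt]{amsart}
\usepackage{amssymb,latexsym,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\let\Re\relax \let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\HH{\mathbb{H}}
\def\eps{\varepsilon}

\begin{document}

\title[A formula for forced circle maps]
{A formula for forced circle maps, with applications to their attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Herman--Avila--Bochi formula from matrices to $C^1$ circle
diffeomorphisms driven by an arbitrary ergodic transformation.
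We deduce that, after adding almost any rotation, such a system either has
finitely many ergodic measures, all hyperbolic, or is conjugate to an ergodic
skew rotation by a fiberwise absolutely continuous map.
This gives the finiteness of physical measures conjectured by Palis, for forced
circle maps.
We also show that strange nonchaotic attractors are open and dense near the
skew shift, for every irrational frequency, as predicted by Hunt and Ott.
\end{abstract}

\maketitle

\section{Introduction}

Palis conjectured~\cite{Palis} that a typical dynamical system has finitely many
physical measures, whose basins cover almost all of phase space.
A basic test case is that of forced circle maps
$$
F_\theta(x,y)=(Tx,\ f_x(y)+\theta),
$$
where $T$ is ergodic and the $f_x$ are circle diffeomorphisms.
Numerical work on quasiperiodic forcing (see~\cite{RBOAG}) suggests that for
typical $\theta$ the fibers either contract onto attracting graphs, which may be
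discontinuous, or move essentially by rotations.

This picture is established in two special situations.
Without forcing, and for $C^3$ maps, it follows from a theorem of
Tsujii~\cite{Tsujii}.
When the $f_x$ are M\"obius maps, one has the inequality of Herman~\cite{Herman},
the formula of Avila and Bochi~\cite{AB}, and the theory of
Kotani~\cite{Kotani}, extended to rotation families and monotonic cocycles by
Avila and Krikorian~\cite{AK}.

For general fiber maps and deterministic forcing, the results we know in this
direction are perturbative.
Linearization is obtained near rotations~\cite{KWYZ}.
Strange nonchaotic attractors, that is, discontinuous attracting graphs, are
obtained by multiscale analysis under strong contraction and arithmetic
hypotheses~\cite{Jager}, following~\cite{Young,Bjerklov}.
Hunt and Ott~\cite{HO} predicted that typical perturbations of the skew shift
have such attractors, and have them robustly.
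They supported the negativity of the exponent by a perturbative computation and
by numerical experiments; we know of no proof.

The idea of~\cite{AB} is to make the angle of rotation complex, so that the
quantity to be averaged becomes a harmonic function which can be evaluated at the
center of a disk.
We will see that this idea does not need matrices.
For $\zeta$ in the upper half-plane, the maps $f_x+\zeta$ glue a sequence of
strips into a Riemann surface.
Its mean modulus per step is harmonic in $\zeta$, and the boundary values
$\Lambda(\theta)$ satisfy
$$
\int_0^1\Lambda(\theta)\,d\theta=\int N(f_x)\,d\mu(x),
$$
where $N(f)$ measures how far $f$ is from a rotation.

The number $\Lambda(\theta)$ decides the dynamics.
Where it is positive, $F_\theta$ is hyperbolic; at almost every parameter where
it vanishes, $F_\theta$ is conjugate to a skew rotation.
This holds for every ergodic base and $C^1$ fiber maps, with no smallness or
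arithmetic condition.
The same function allows us to prove the prediction of Hunt and Ott.

For a single analytic diffeomorphism, the gluing is Arnold's construction of the
complex rotation number~\cite{Arnold}.
Buff and Goncharuk~\cite{BG} found its asymptotics at infinity and a
length--area inequality at rational rotation numbers; Lemmas~\ref{L:infinity}
and~\ref{L:gates} below are versions of their results for cocycles.

\section{The formula}

\begin{notation}
We write $\TT=\RR/\ZZ$, and $\HH$ for the upper half-plane.
Let $\mathcal D$ be the space of $C^1$ maps $f\colon\RR\to\RR$ with $f'>0$ and
$f(y+1)=f(y)+1$, with the $C^1$ topology.
Let $T$ be an invertible ergodic transformation of a standard probability space
$(X,\mu)$.
A \textbf{cocycle} is a measurable map $x\mapsto f_x$ from $X$ to a compact
subset of $\mathcal D$. We put $L=\sup|\log f_x'|$.

The map $F_\theta$ acts on $X\times\TT$. When $\theta$ is fixed, we write $f^n_x$
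for the fiber maps of $F_\theta^n$, lifted to $\RR$.
By an \textbf{invariant measure} we mean an $F_\theta$-invariant probability
$\nu$ that projects to $\mu$. Such measures exist. We set
$$
\lambda(\nu)=\int\log f_x'(y)\,d\nu,\qquad
\rho(\theta)=\int(f_x(y)+\theta-y)\,d\nu .
$$
The fibered rotation number $\rho(\theta)$ equals $\lim f_x^n(0)/n$ for a.e.\ $x$.
So it does not depend on $\nu$, and it is nondecreasing in $\theta$.
\end{notation}

Every $f\in\mathcal D$ has a conformal welding. This is a pair of conformal maps
$\phi^\pm$ from the upper and lower half-planes onto the two sides of a
quasi-line, which commute with $z\mapsto z+1$ and satisfy $\phi^+=\phi^-\circ f$
on $\RR$. The pair is unique up to a common translation.
Let $b^\pm$ be the limit of $\phi^\pm(z)-z$ as $\Im z\to\pm\infty$, and define
$$
N(f)=\Im(b^+-b^-).
$$
Computing the area between $\phi^-(\RR-iR)$ and $\phi^+(\RR+iR)$ for large $R$,
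we see that $N(f)$ is the sum of the integrals of $|(\phi^\pm)'-1|^2$ over the
two half-cylinders. Thus $N(f)>0$ unless $f$ is a translation.

\begin{example}
Suppose that $f$ is $w\mapsto(w+a)/(1+\bar aw)$ in the coordinate
$w=e^{2\pi iy}$. The welding maps are $w/(1+\bar aw)$ and $(w-a)/(1-|a|^2)$.
If $A\in\mathrm{SL}(2,\RR)$ is the corresponding matrix, then
$$
N(f)=-\frac1{2\pi}\log(1-|a|^2)=\frac1\pi\log\frac{\|A\|+\|A\|^{-1}}2 .
$$
Up to the factor $1/\pi$, this is the quantity of~\cite{AB}.
\end{example}

Now let $\zeta=\theta+it\in\HH$.
In section~\ref{S:formula} we construct univalent maps $H_x$ of the strip
$0\le\Im z\le t$, commuting with $z\mapsto z+1$, and constants $c(x)$, such that
\begin{equation}\label{E:glue}
H_{Tx}(f_x(y)+\zeta)=H_x(y)+c(x)\qquad\text{for $y\in\RR$.}
\end{equation}
We define
$$
\tau(\zeta)=\int c\,d\mu,\qquad
\Lambda(\theta)=\limsup_{t\to0}\Im\tau(\theta+it).
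$$

\begin{theorem}\label{T:formula}
For every cocycle,
$$
\int_0^1\Lambda(\theta)\,d\theta=\int N(f_x)\,d\mu(x).
$$
Moreover, there is an absolute constant $C$ such that
$0\le\Lambda(\theta)\le C|\lambda(\nu)|$ for every $\theta$ and every ergodic
invariant measure $\nu$ of $F_\theta$.
\end{theorem}

We call $F_\theta$ \textbf{hyperbolic} if the following conditions hold:
\begin{itemize}
\item There are only finitely many ergodic invariant measures.
\item Each of them has nonzero exponent and is carried by a measurable invariant
graph with finitely many points in each fiber. The graph is called attracting or
repelling according as the exponent is negative or positive.
\item For a.e.\ $x$, every point of the fiber which is not on a repelling graph is
forward asymptotic to a point of that fiber on an attracting graph.
\end{itemize}

We call $F_\theta$ \textbf{elliptic} if it has only one invariant measure, and
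this measure has a density $\kappa$ with respect to $d\mu\,dy$ such that
$\kappa\in L^2$ and $\log\kappa\in L^1$.
In this case the maps $y\mapsto\int_0^y\kappa(x,y')\,dy'$ are absolutely
continuous homeomorphisms with absolutely continuous inverses. They conjugate
$F_\theta$ to an ergodic skew rotation $(x,y)\mapsto(Tx,y+\varphi(x))$.

Our main result is:

\begin{theorem}\label{T:dichotomy}
For every cocycle, $F_\theta$ is hyperbolic whenever $\Lambda(\theta)>0$, and it
is elliptic for almost every $\theta$ with $\Lambda(\theta)=0$.
\end{theorem}

Theorems~\ref{T:formula} and~\ref{T:dichotomy} are proved in
sections~\ref{S:formula} and~\ref{S:dichotomy}.
They have the following immediate consequence.

\begin{corollary}
Suppose that $X$ is a compact metric space.
For almost every $\theta$, there are finitely many invariant measures of
$F_\theta$ whose basins cover $\mu\times\mathrm{Leb}$-almost all of $X\times\TT$.
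Unless a.e.\ $f_x$ is a translation, $F_\theta$ is hyperbolic for a set of
$\theta$ of positive measure.
\end{corollary}

This applies, for instance, to the forced Arnold map
$$
(x,y)\mapsto\Big(x+\alpha,\ y+\theta+\frac a{2\pi}\sin2\pi y+b\sin2\pi x\Big)
$$
for every irrational $\alpha$, every $|a|<1$ and every $b$.

\begin{remark}
When $X$ is a point, Theorem~\ref{T:dichotomy} says that for any $C^1$ circle
diffeomorphism $f$ and a.e.\ $\theta$, the map $f+\theta$ is Morse--Smale or is
absolutely continuously conjugate to an irrational rotation.
In particular, the Denjoy counterexamples in such a family have measure zero.
Under smooth quasiperiodic forcing, we do not decide whether the conjugacy is
smooth for a.e.\ elliptic parameter.
\end{remark}

\section{Proof of Theorem~\ref{T:formula}}\label{S:formula}

For use in section~\ref{S:sna}, we allow gluing maps more general than
$f_x+\zeta$.
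A \textbf{complex cocycle} is a measurable family of $C^1$ curves
$g_x\colon\RR\to\CC$ such that $g_x(y)-y$ is $1$-periodic and uniformly bounded,
and
\begin{equation}\label{E:bounds}
|g_x'|\le K,\qquad \Re g_x'\ge 1/K,\qquad \Im g_x\ge t
\end{equation}
for some $K,t>0$.
Complex cocycles form an open set in an affine space over the Banach space of
bounded measurable families $e=(e_x)$ of periodic $C^1$ functions. We write
$$
\|e\|_t=t^{-1}\sup|e_x|+\sup|e_x'| .
$$
Let $S_x$ be the closed region between $\RR$ and the graph $g_{T^{-1}x}(\RR)$.

\begin{lemma}\label{L:glue}
For each complex cocycle $g$ there is a unique family of continuous injective maps
$H_x\colon S_x\to\CC$, holomorphic in the interior, and of numbers $c(x)$, with the
following properties: $H_x(0)=0$, the functions $H_x(z)-z$ are $1$-periodic and
uniformly bounded, $c$ is bounded, and
$$
H_{Tx}(g_x(y))=H_x(y)+c(x).
$$
These objects are measurable in $x$. Putting $\tau(g)=\int c\,d\mu$, we have:
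\begin{itemize}
\item[(a)] $\Im\tau(g)=\int\mathcal A\,d\mu$, where
$\mathcal A(x)=\iint_{S_x/\ZZ}|H_x'|^2$.
\item[(b)] $\tau$ is holomorphic. Under~\eqref{E:bounds},
$|D\tau(g)e|\le C(K)\,\Im\tau(g)\,\|e\|_t$.
\item[(c)] For $g=f+\zeta$, the number $H_x'(y+\zeta/2)$ is holomorphic in $\zeta$.
\end{itemize}
\end{lemma}

By uniqueness, adding a bounded measurable integer-valued function of $x$ to $g$
adds its mean to $\tau(g)$.

We abbreviate $\tau(\zeta)=\tau(f+\zeta)$.
The next two lemmas describe this function at the two ends of $\HH$.

\begin{lemma}\label{L:infinity}
$\Im\tau(\theta+it)-t\to\int N(f_x)\,d\mu$ as $t\to\infty$, uniformly in $\theta$.
\end{lemma}

\begin{lemma}\label{L:gates}
For each $n\ge1$ there is $t_n>0$ such that, for all $\theta$, all $0<t<t_n$ and
every invariant measure $\nu$ of $F_\theta$,
$$
|\tau(\theta+it)-\rho(\theta)|^2\le
\frac Cn\,\Im\tau(\theta+it)\int(1+L+\log n+M_n)\,d\nu .
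$$
Here $M_n(x,y)=\max_{j\le n}|\log(f_x^j)'(y)|$, and $C$ is an absolute constant.
\end{lemma}

Taking $n=1$, we get
\begin{equation}\label{E:horo}
|\tau(\theta+it)-\rho(\theta)|^2\le C(1+2L)\,\Im\tau(\theta+it)
\qquad\text{for $t<t_1$.}
\end{equation}
In particular $\Im\tau$ is bounded near $\RR$.
So $\Im\tau(\theta+it)-t$ is a bounded harmonic function, periodic in $\theta$.
Its mean over $\theta$ does not depend on $t$, and its boundary values are
$\Lambda(\theta)$ almost everywhere.
The formula now follows from Lemma~\ref{L:infinity}.

If $\nu$ is ergodic, then $\frac1n\int M_n\,d\nu\to|\lambda(\nu)|$ by Birkhoff's
theorem.
Bound the left side of Lemma~\ref{L:gates} from below by $(\Im\tau)^2$, and let
first $t\to0$ and then $n\to\infty$. This gives
$\Lambda(\theta)\le C|\lambda(\nu)|$.
It remains to prove the three lemmas.

\subsection{Proof of Lemma~\ref{L:glue}}

Write $g=g_{T^{-1}x}$ and $v=\Im g\circ(\Re g)^{-1}$. The map
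$$
\Phi_x(y+is)=u+is\,v(u),\qquad\text{where } u=(1-s)y+s\Re g(y),
$$
sends the strip $0\le s\le1$ onto $S_x$. It is bi-Lipschitz, uniformly in $x$,
and satisfies $\Phi_x(y)=y$ and $\Phi_x(y+i)=g(y)$.

Define a Beltrami coefficient on $\CC$ whose value at $w-in$, for $0<\Im w<1$ and
$n\in\ZZ$, is that of $\Phi_{T^nx}$ at $w$.
Let $W_x$ be the quasiconformal solution fixing $0$ and $1$.
By the theorem of Ahlfors and Bers~\cite{AhB}, it exists, is unique, and depends
measurably and holomorphically on the coefficient.
Uniqueness gives
$$
W_x(w+1)=W_x(w)+1,\qquad W_{Tx}(w)=W_x(w-i)+c(x),
$$
where $c(x)=-W_x(-i)$. We put $H_x=W_x\circ\Phi_x^{-1}$.
The uniform bounds follow from compactness of normalized quasiconformal maps with
bounded dilatation.

Any other family as in the statement glues to a solution $W$ of the same Beltrami
equation, with at most linear growth.
Then $W\circ W_x^{-1}(w)-w$ is entire, periodic and of polynomial growth, hence
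constant. This proves uniqueness.

The area of $W_x(\{-n\le\Im w\le0\})/\ZZ$ is $\sum_{j=1}^n\mathcal A(T^jx)$.
It also equals $\Im\sum_{j=0}^{n-1}c(T^jx)+O(1)$. This gives (a).

For (b), perturb $g$ by $e$. With $e$ taken at $T^{-1}x$, put
$$
\Psi(z)=z+\frac{\Im z}{v(\Re z)}\;e\big((\Re g)^{-1}(\Re z)\big)
\qquad\text{for $z\in S_x$.}
$$
This map fixes $\RR$, sends $g(y)$ to $g(y)+e(y)$, and satisfies
$|D\Psi-I|\le C(K)\|e\|_t$.
So if $\|e\|_t<\eps(K)$, we may use the charts $\Psi\circ\Phi_x$ to construct the
objects attached to $g+e$.
These charts are complex affine in $e$, so their Beltrami coefficients are
holomorphic in $e$.
Hence $\tau$ is a holomorphic map from the ball $\|e\|_t<\eps(K)$ to $\HH$, and the
Schwarz--Pick lemma gives the bound on $D\tau$.

Finally, take $g=f+\zeta_0$ and $e=\zeta-\zeta_0$.
Then $\Psi(y+\zeta_0/2)=y+\zeta/2$, so $H_x(y+\zeta/2)$ is the value of $W_x$ at a
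point independent of $\zeta$. It is therefore holomorphic in $\zeta$, and so is its
$y$-derivative.
\qed

\subsection{Proof of Lemma~\ref{L:infinity}}

We start with an observation that will be used again.
Let $P$ be univalent on a horizontal strip and commute with $z\mapsto z+1$.
The functions $(P(z+u)-P(z))/u$, for $0\le u\le1$, form a homotopy from $P'$ to $1$
through periodic functions without zeros. Hence
\begin{equation}\label{E:wind}
\text{$\log P'$ is $1$-periodic.}
\end{equation}
So $P''/P'$ has zero mean on horizontal lines.
By Koebe's theorem it is bounded at distance $1$ from the boundary. By its Fourier
expansion, it is then $O(e^{-2\pi r})$ at distance $r\ge2$ from the boundary.

Now let $\phi^\pm$ be the welding maps of $f_x$, normalized by $b^+=0$.
The functions $\phi^\pm(z)-z$ are bounded uniformly in $x$.
Define $P$ by
\begin{align*}
P(\phi^+(z))&=H_x(z)&&\text{for $0\le\Im z\le t$,}\\
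P(\phi^-(z))&=H_{Tx}(z+\zeta)-c(x)&&\text{for $-t\le\Im z\le0$.}
\end{align*}
The two definitions agree on the welding curve by~\eqref{E:glue}, and $P$ is
injective because $W_x$ is.
Since quasi-lines are removable, $P$ is univalent on a strip $|\Im w|<t-O(1)$.
By the observation, $P(w)=w+b+o(1)$ on $|\Im w|\le2t/3$, for some constant $b$.
Here and below, $o(1)$ is uniform in $x$ and $\theta$.

Let $\beta(x)$ be the mean of $H_x(z)-z$ on a horizontal line.
Averaging the two equations over $\Im z=\pm t/2$, we find
$$
\beta(x)=b^++b+o(1),\qquad \zeta+\beta(Tx)-c(x)=b^-+b+o(1).
$$
Thus $c(x)=\zeta+b^+-b^-+\beta(Tx)-\beta(x)+o(1)$.
Take imaginary parts and integrate.
\qed

\subsection{Proof of Lemma~\ref{L:gates}}

We need a trace inequality.
Let $G$ be a continuous $W^{1,2}$ function on the unit square, and let
$\pi_0,\pi_1$ be probability measures on two of its sides, with densities at most
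$D$. Then
\begin{equation}\label{E:trace}
\Big|\int G\,d\pi_0-\int G\,d\pi_1\Big|^2\le C\log(eD)\iint|\nabla G|^2 .
\end{equation}
Indeed, the cosine coefficients of $G$ on a side satisfy
$$
\Big|\hat G_0-\iint G\Big|^2+\sum_{m\ge1}m|\hat G_m|^2\le C\iint|\nabla G|^2 .
$$
Those of $\pi_i$ are bounded and have sum of squares at most $D$, so
$\sum_{m\ge1}|\hat\pi_{i,m}|^2/m\le C\log(eD)$.
The Cauchy--Schwarz inequality gives~\eqref{E:trace}.

Fix $(x,y)$. Put $D_j=(f_x^j)'(y)$ and $\sigma_j=\sum_{i=1}^j1/D_i$, with
$\sigma_0=0$.
On the square $0\le r,\sigma\le\sigma_n$, define
$$
G(r,\sigma)=H_{T^jx}\big(f_x^j(y+tr)+itD_j(\sigma_j-\sigma)\big)
-\sum_{i=0}^{j-1}c(T^ix)
\quad\text{if $\sigma_{j-1}\le\sigma\le\sigma_j$.}
$$
By~\eqref{E:glue}, $G$ is continuous and $G(r,0)=H_x(y+tr)$.

Since $\sigma_n\le ne^{nL}$ and the functions $\log f_x'$ are equicontinuous, we can
choose $t_n$, independent of $x,y,\theta$, with the following property.
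For $t<t_n$, $j\le n$ and $0\le r\le\sigma_n$,
$$
\tfrac12\le (f_x^j)'(y+tr)/D_j\le2,\qquad f_x^j(y+tr)-f_x^j(y)<1 .
$$
Then each layer of the square is mapped injectively and $2$-quasiconformally into
$S_{T^jx}/\ZZ$. Therefore
$$
\iint|\nabla G|^2\le4\sum_{j=1}^n\mathcal A(T^jx).
$$

Let $\delta=e^{-L}/2$.
Let $\pi_0$ be the uniform measure on $0\le r\le\delta$, on the side $\sigma=0$.
Let $\pi_1$ be the measure on the side $\sigma=\sigma_n$ under which $f_x^n(y+tr)$
is uniform on $[f_x^n(y),f_x^n(y)+\delta t]$.
Both fit in the square, because $\delta\le1/D_1$ and $2\delta\le1$.
After rescaling the square to unit size, their densities are at most
$D=4ne^{2M_n+L}$.

Let $\psi(x,y)$ be the mean of $H_x$ over $[y,y+\delta t]$, minus $y$.
This is a bounded function on $X\times\TT$, and
$$
\int G\,d\pi_1-\int G\,d\pi_0=
\psi(F_\theta^n(x,y))-\psi(x,y)+f_x^n(y)-y-\sum_{i=0}^{n-1}c(T^ix).
$$
The $\nu$-integral of the right side is $n(\rho-\tau)$.
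By~\eqref{E:trace}, Cauchy--Schwarz and Lemma~\ref{L:glue}(a),
$$
n^2|\tau-\rho|^2\le C\,n\,\Im\tau\int\log(eD)\,d\nu .
$$
This proves the lemma, and with it Theorem~\ref{T:formula}.
\qed

\section{Proof of Theorem~\ref{T:dichotomy}}\label{S:dichotomy}

The first assertion follows from Theorem~\ref{T:formula} and the next lemma.
Its proof uses standard arguments of Pesin theory; compare~\cite{RW}.

\begin{lemma}\label{L:hyp}
If $|\lambda(\nu)|\ge\chi>0$ for all ergodic invariant measures of $F_\theta$, then
$F_\theta$ is hyperbolic.
\end{lemma}

For the second assertion, let $Z=\{\theta:\Lambda(\theta)=0\}$.
In Kotani theory, the analogue of the following lemma comes from the Thouless
formula, which identifies $\Re\tau$ with $\rho$ on the whole real line.
That identity fails here, already without forcing (see the ``bubbles''
of~\cite{BG}). We use instead the averaging of Aleksandrov~\cite{Aleksandrov}.

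\begin{lemma}\label{L:angular}
For a.e.\ $\theta\in Z$, we have $\Im\tau(\theta+it)=O(t)$ as $t\to0$.
\end{lemma}

Let $V_\theta$ be the space of complex-valued invariant densities,
$$
V_\theta=\{\kappa\in L^2(X\times\TT):\ \kappa(F_\theta(x,y))\,f_x'(y)=\kappa(x,y)\}.
$$
If $\kappa\in V_\theta$, then $|\kappa|\in V_\theta$. Also, $\int\kappa(x,y)\,dy$ is
a.e.\ constant, by ergodicity of $T$.
For $\zeta=\theta+it$, define
$$
k_t(x,y,s)=H_x'(y+its)\ \text{ on } X\times\TT\times[0,1],
\qquad \kappa_t=\int_0^1k_t\,ds .
$$
By Lemma~\ref{L:glue}(a),
\begin{equation}\label{E:norm}
\|k_t\|_2^2=\Im\tau(\theta+it)/t .
\end{equation}

\begin{lemma}\label{L:density}
If $\Im\tau(\theta+it)=O(t)$, then $\kappa_t$ is bounded in $L^2$ as $t\to0$, and
its weak limit points are elements of $V_\theta$ with integral $1$.
\end{lemma}

\begin{lemma}\label{L:unique}
For all but countably many $\theta$, the only element of $V_\theta$ with integral
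$0$ is the zero function.
\end{lemma}

So for a.e.\ $\theta\in Z$, the space $V_\theta$ is spanned by a single probability
density $\kappa$, and $\kappa_t\to\kappa$ weakly.
The measure $\nu=\kappa\,d\mu\,dy$ is ergodic, since $\kappa1_B\in V_\theta$ for
every invariant set $B$.

\begin{lemma}\label{L:log}
For a.e.\ $\theta\in Z$, this density satisfies $\log\kappa\in L^1$.
\end{lemma}

For such $\theta$, the map $F_\theta$ is conjugate to a skew rotation which is
ergodic for $\mu\times\mathrm{Leb}$.
This skew rotation has no other invariant measure, by Furstenberg's
argument~\cite{Furstenberg}: the vertical translates of any invariant measure are
invariant and average to the ergodic measure $\mu\times\mathrm{Leb}$, so they
coincide with it.
Thus $F_\theta$ is elliptic, and Theorem~\ref{T:dichotomy} is reduced to the five
lemmas.

\subsection{Proof of Lemma~\ref{L:hyp}}

Let $\nu$ be ergodic with $\lambda(\nu)\le-\chi$, and put
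$$
E=\{(x,y):\ (f_x^n)'(y)\le e^{-n\chi/2}\text{ for all }n\ge1\}.
$$
By the maximal ergodic theorem, $\log f_x'+\chi/2$ has nonnegative integral over the
complement of $E$. Hence $\nu(E)\ge\chi/(2L)$.
By equicontinuity there is $r\in(0,1/2)$, independent of $\nu$, such that for
$(x,y)\in E$ the lengths of the intervals $f_x^n([y-r,y+r])$ tend to zero.

Choose a countable generating algebra of sets $B\subset X$.
Call a point generic for $\nu$ if its Birkhoff averages of all the functions
$1_B(x)e^{2\pi imy}$ converge to their $\nu$-integrals.
If $(x,y)\in E$ is generic, so is every point of $\{x\}\times[y-r,y+r]$.
So the generic points of $\nu$ have $\mu\times\mathrm{Leb}$-measure at least
$r\chi/L$.
These sets are disjoint for different $\nu$. Therefore only finitely many ergodic
measures have negative exponent.

Let $\nu_x$ be the conditional measures of $\nu$.
There is $p>0$ such that, for a set of $x$ of positive measure, one of the
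contracted intervals has $\nu_x$-mass at least $p$.
Given $\eps>0$, for such $x$ and all large $n$, some interval of length $\eps$ has
$\nu_{T^nx}$-mass at least $p$.
By ergodicity of $T$, a.e.\ $\nu_x$ has this property for every $\eps$, and so has
an atom.
The invariant function $\nu_x(\{y\})$ is then a positive constant $\nu$-a.e.
Thus $\nu$ is carried by a graph with finitely many points per fiber.

The same arguments apply to $F_\theta^{-1}$ and the measures with positive exponent.
Let $\Gamma_x$ be the finite set of points of all these graphs over $x$.
It is nonempty, and every invariant measure is carried by $\Gamma$.

For a.e.\ $x$, a point $y$ of an attracting graph has an iterate in $E$.
So the points of $\RR$ forward asymptotic to $y$ form a bounded interval with $y$
in its interior.
Its endpoints are measurable and equivariant functions of $(x,y)$. They carry
invariant measures, and hence belong to $\Gamma_x$.
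Thus $y$ attracts both adjacent components of $\TT\setminus\Gamma_x$.
The same holds for repelling points in backward time.

If a component had two repelling endpoints, its length would therefore tend to zero
in backward time.
This is impossible for a.e.\ $x$, by Poincar\'e recurrence applied to the least
length of a component of $\TT\setminus\Gamma_x$.
So every component has an attracting endpoint.
\qed

\subsection{Proof of Lemma~\ref{L:angular}}

By~\eqref{E:horo}, $\tau(\theta+it)\to\rho(\theta)$ for every $\theta\in Z$.

For $a\in\RR$, the function $1/(a-\tau)$ maps $\HH$ to $\HH$.
Let $\omega_a$ be the measure in its Herglotz representation,
$$
\Im\frac1{a-\tau(\theta+it)}=q_at+\int\frac{t\,d\omega_a(s)}{(s-\theta)^2+t^2},
\qquad q_a\ge0.
$$
The integral of the left side over $a$ is $\pi$.
By uniqueness of the representation, $\int\omega_a\,da$ is Lebesgue measure.

Since $\rho$ is monotone, $\rho^{-1}(a)$ has at most one point for all but countably
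many $a$. Fix such an $a$.
On $Z\setminus\rho^{-1}(a)$, the left side above tends to zero as $t\to0$.
So this set carries no absolutely continuous part of $\omega_a$. It carries no
singular part either, since the singular part lives where the left side tends to
infinity.
Hence $\omega_a|_Z$ is zero or a single atom.

If $\theta$ is an atom of $\omega_a$, then
$|a-\tau(\theta+it)|\le t/\omega_a(\{\theta\})$, so $\Im\tau(\theta+it)=O(t)$.
Consequently the Borel subset of $Z$ on which the conclusion fails is
$\omega_a$-null for a.e.\ $a$. It is therefore Lebesgue null.
\qed

\subsection{Proof of Lemma~\ref{L:density}}

Boundedness follows from~\eqref{E:norm}, and $\int\kappa_t\,dy=1$ because
$H_x(z+1)=H_x(z)+1$.
Put $h_t(x,y)=\int_0^1H_x(y+its)\,ds$, so that $\partial_yh_t=\kappa_t$.
Both $H_x(y)$ and $H_x(y+it)$ differ from $h_t(x,y)$ by at most
$t\int_0^1|k_t|\,ds$, which tends to zero in $L^2$.
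By~\eqref{E:glue}, the periodic function
$$
h_t(Tx,f_x(y)+\theta)-h_t(x,y)-c(x)
$$
tends to zero in $L^2$.
Its $y$-derivative $(\kappa_t\circ F_\theta)f_x'-\kappa_t$ is bounded in $L^2$, and
so tends weakly to zero.
The operator $\kappa\mapsto(\kappa\circ F_\theta)f_x'$ is bounded on $L^2$, and the
lemma follows.
\qed

\subsection{Proof of Lemma~\ref{L:unique}}

Otherwise, for uncountably many $\theta$, the space $V_\theta$ contains a real
function with norm $1$ and integral $0$.
Since $\RR\times L^2$ is separable, we can choose such functions
$\kappa\in V_\theta$ and $\kappa^{j}\in V_{\theta+\eps_j}$ with $0\ne\eps_j\to0$ and
$\kappa^j\to\kappa$ in $L^2$.
Their integrals vanish on a.e.\ fiber.

So $h(x,y)=\int_0^y\kappa(x,y')\,dy'$ is periodic in $y$. It satisfies
$$
h(Tx,f_x(y)+\theta)=h(x,y)+b(x)
$$
for some $b\in L^2(\mu)$.
Integrate this against the signed measure $\kappa^j\,d\mu\,dy$, which is invariant
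under $F_{\theta+\eps_j}$. The term $b$ contributes nothing, and we get
$$
\iint\big(h(x,y-\eps_j)-h(x,y)\big)\,\kappa^j\,d\mu\,dy=0 .
$$
Dividing by $-\eps_j$ and passing to the limit gives $\|\kappa\|_2^2=0$, a
contradiction.
\qed

\subsection{Proof of Lemma~\ref{L:log}}

We first show that $k_t\to\kappa$ strongly, viewing $\kappa$ as a function
independent of $s$.
Subtract $f_x(y)+\theta$ from both sides of~\eqref{E:glue} and integrate against
$\nu=\kappa\,d\mu\,dy$. By invariance,
$$
\tau(\theta+it)-\rho(\theta)=\int\big(H_x(y+it)-H_x(y)\big)\,d\nu
=it\,\langle\kappa_t,\kappa\rangle .
$$
Taking imaginary parts and using~\eqref{E:norm}, we get
$\|k_t\|_2^2=\Re\langle\kappa_t,\kappa\rangle$. Hence
$$
\|k_t-\kappa\|_2^2=\|\kappa\|_2^2-\Re\langle\kappa_t,\kappa\rangle\to0 .
$$

Next we apply Herman's idea a second time, to the function
$$
U(\zeta)=\iint\log|H_x'(y+\zeta/2)|\,d\mu\,dy .
$$
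By Koebe's theorem and periodicity, the integrand is bounded, locally uniformly in
$\zeta$. So $U$ is harmonic, by Lemma~\ref{L:glue}(c).
By~\eqref{E:wind}, the mean of $\log|H_x'|$ is the same on all horizontal lines.
Thus Jensen's inequality gives
$$
U(\theta+it)=\iiint\log|k_t|\le\frac12\log\frac{\Im\tau(\theta+it)}t .
$$
By Lemma~\ref{L:angular} and Harnack's inequality, $U$ is bounded above in a
truncated Stolz angle at a.e.\ point of $Z$.

We use two classical theorems (see~\cite[Chapter~6]{Pommerenke}).
At a.e.\ boundary point, a holomorphic function either has a finite angular limit or
has dense image on every Stolz angle (Plessner). Unless the function is identically
zero, its angular limits vanish only on a null set (Privalov).
Applied to a holomorphic function with modulus $e^U$, they show that $U(\theta+it)$
has a finite limit for a.e.\ $\theta\in Z$.

For such $\theta$, take a sequence $t\to0$ along which $k_t\to\kappa$ almost
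everywhere. By Fatou's lemma,
$$
\iint(\kappa-\log\kappa)\le\liminf\iiint\big(|k_t|-\log|k_t|\big)<\infty .
$$
This proves the lemma, and with it Theorem~\ref{T:dichotomy}.
\qed

\section{Robust strange nonchaotic attractors}\label{S:sna}

Fix an irrational $\alpha$ and an integer $d\ge1$.
Let $\mathcal T^r$ be the space of $C^r$ functions $f\colon\RR^2\to\RR$ such that
$$
f(x+1,y)=f(x,y)+d,\qquad f(x,y+1)=f(x,y)+1,\qquad
\partial_xf>0,\qquad \partial_yf>0 .
$$
Each $f$ defines a diffeomorphism $F(x,y)=(x+\alpha,f(x,y))$ of $\TT^2$.
For $d=1$, these include all forced circle maps that are $C^1$-close to the skew
shift $(x+\alpha,y+x)$.
We regard $f$ as a cocycle over $X=[0,1)$, and write $\Lambda(f)$ for the value of
$\Lambda$ at $\theta=0$.

In this class every invariant graph is strange: it does not agree a.e.\ with a
continuous finite-valued graph.
Indeed, the latter would be an invariant union of disjoint closed curves, all in the
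same homology class $(p,q)$ with $p\ne0$. But $F$ sends this class to $(p,q+dp)$.
So if $F$ is hyperbolic, almost every point is attracted to one of finitely many
strange nonchaotic attractors.

\begin{theorem}\label{T:sna}
Let $3\le r\le\infty$. The set of $f\in\mathcal T^r$ for which $F$ is hyperbolic is
open and dense.
It contains $dx+\phi(y)$ for every $C^r$ map $\phi\in\mathcal D$ which is not a
translation.
For every $f$ outside this set, $F$ preserves a probability measure with density in
$L^2$.
\end{theorem}

Before the proof, we record an identity.
Let $g(x,y)$ be a complex cocycle with $g(x+1,y)=g(x,y)+d$.
Translations of the base commute with $T$, and the mean of $\lfloor x+u\rfloor$ over
$[0,1)$ is $u$. Therefore
\begin{equation}\label{E:shift}
\tau\big(g(\cdot+u,\cdot)\big)=\tau(g)+du\qquad\text{for $u\in\RR$.}
\end{equation}
Following the treatment of monotonic matrix cocycles in~\cite{AK}, we will extend
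this to complex $u$, exactly for analytic maps and approximately for smooth ones.

\begin{example}\label{Ex:model}
Let $f(x,y)=dx+\phi(y)$, with $\phi\in\mathcal D$.
Adding $\theta$ to $f$ amounts to translating the base.
By~\eqref{E:shift}, $\Lambda(\theta)$ does not depend on $\theta$.
So Theorem~\ref{T:formula} gives $\Lambda(f)=N(\phi)$.
In particular, for every irrational $\alpha$ and every $0<|a|<1$, the map
$$
(x,y)\mapsto\Big(x+\alpha,\ y+x+\frac a{2\pi}\sin2\pi y\Big)
$$
is hyperbolic, and its exponents are bounded away from zero uniformly in $\alpha$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{T:sna}]
Consider the complex cocycles $g_t=f+it\,\partial_xf$ for $0<t\le1$, and let
$m(t)=\Im\tau(g_t)$.
The constants $C$ below are locally uniform in $f\in\mathcal T^3$.

Differentiating~\eqref{E:shift} at $u=0$ gives
$D\tau(g_t)(\partial_xf+it\,\partial_x^2f)=d$.
Since $D\tau$ is complex linear,
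$$
\frac{\partial}{\partial t}\tau(g_t)=D\tau(g_t)(i\,\partial_xf)
=id+D\tau(g_t)(t\,\partial_x^2f).
$$
We have $\Im g_t\ge t/C$ and $\|t\,\partial_x^2f\|_t\le C$.
So Lemma~\ref{L:glue}(b) yields
$$
|m'(t)-d|\le C\,m(t).
$$
It follows that $m(t)\le e^Cm(1)$, and then that $m$ is Lipschitz on $(0,1]$, locally
uniformly in $f$.
For fixed $t$, the number $m(t)$ is continuous in $f$.
Hence the limit $m(0^+)$ exists and is continuous in $f$, and $m(t)=O(t)$ if
$m(0^+)=0$.

Along the segment from $f+it$ to $g_t$, Lemma~\ref{L:glue}(b) bounds the derivative
of $\log\Im\tau$ by $C$. Therefore
$$
C^{-1}m(t)\le\Im\tau(f+it)\le C\,m(t).
$$
If $m(0^+)>0$, then $\Lambda(f)>0$, and $F$ is hyperbolic by
Theorem~\ref{T:dichotomy}.
If $m(0^+)=0$, then Lemma~\ref{L:density} provides a nonzero $\kappa\in V_0$. So
$|\kappa|$ is an invariant density in $L^2$, and $F$ is not hyperbolic.
This proves the last assertion. It also shows that the hyperbolic set coincides with
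$\{\Lambda(f)>0\}$ and is open.
The second assertion follows from Example~\ref{Ex:model}.

To prove density, it is enough to approximate those $f\in\mathcal T^r$ for which
$f-dx-y$ is a trigonometric polynomial. Put
$$
f^s=(1-s)f+s\Big(dx+y+\frac1{4\pi}\sin2\pi y\Big)\in\mathcal T^r,
\qquad 0\le s\le1 .
$$
Choose $\delta>0$ so small that, for all $s$, the function $f^s(x+i\eps,y)+it$ is a
complex cocycle whenever $0\le\eps,t\le\delta$ and $(\eps,t)\ne(0,0)$.
For $t>0$, the function
$$
u\mapsto\tau\big(f^s(\cdot+u,\cdot)+it\big)-du
$$
is holomorphic near the segment $[0,i\delta]$.
By~\eqref{E:shift} it is constant.
Comparing its values at the two endpoints and letting $t\to0$, we obtain
$$
\Lambda(f^s)=\Im\tau\big(f^s(\cdot+i\delta,\cdot)\big)-d\delta .
$$
By Lemma~\ref{L:glue}(b), the right side is real analytic in $s\in[0,1]$.
It is positive at $s=1$ by Example~\ref{Ex:model}, so it has only finitely many
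zeros.
Hence $f^s$ gives a hyperbolic map for all small $s>0$.
\end{proof}

\end{document}
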